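\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{times}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{prop*}{Proposition}
\newtheorem*{lemma*}{Lemma}
\newtheorem*{corollary*}{Corollary}
\numberwithin{equation}{subsection}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\CH}{\mathit{CH}}
\newcommand{\MU}{\mathit{MU}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Real}{\mathrm{Re}}
\newcommand{\ul}{\underline}
\newcommand{\tU}{\widetilde{U}}

\title[Chow groups of classifying spaces]{Chow groups of classifying spaces and representations on Morava $K$-theory}
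\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finite group. Totaro has asked whether six properties of the algebraic classifying space $BG$ are equivalent. We prove that three of them are: the weak Chow K\"unneth property, the Chow K\"unneth property, and being mixed Tate. The other three do not imply these. We also prove Totaro's conjecture comparing Chow groups with complex cobordism for every finite group whose classifying space is mixed Tate. The method is to let $G$ act on motivic Morava $K$-theory, where $BG$ behaves like a smooth projective variety.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

Let $G$ be a finite group and $k$ a field of characteristic zero. The algebraic classifying space $BG$ of \cite{MV,Totaro1} is a direct limit of smooth $k$-varieties, and these varieties are not proper. Our aim is to make an argument written for smooth proper varieties work for $BG$ anyway, by changing the coefficients from $\bZ$ to Morava $K$-theory. The outcome can be stated without any homotopy theory:

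\begin{theorem*}
The following conditions on $G$ are equivalent.
\begin{enumerate}
\item[(a)] The weak Chow K\"unneth property: $\CH^*BG \to \CH^*BG_F$ is surjective for every finitely generated field $F$ over $k$.
\item[(b)] The product $\CH^*BG \otimes \CH^*BG \to \CH^*(BG \times BG)$ is surjective.
\item[(c)] The Chow K\"unneth property: $\CH^*BG \otimes \CH_*Y \to \CH_*(BG \times Y)$ is an isomorphism for every separated $k$-scheme $Y$ of finite type.
\item[(d)] The motive of $BG$, with integer coefficients, is mixed Tate.
\end{enumerate}
If $k$ is algebraically closed, they are also equivalent to
\begin{enumerate}
\item[(e)] The ring $\CH^*BG_F$ is finitely generated for every field $F$ over $k$.
\end{enumerate}
\end{theorem*}

We call this the main theorem, and prove it in \S\ref{sec:tate}.

\subsection{Totaro's question}
\label{intro:question}
In \cite{Totaro3}, Totaro lists six properties of a finite group and asks whether they are all equivalent, as the known examples suggested. Three of them are (a), (c) and (d). The others are that $BG$ is stably rational, that its birational motive is trivial, and that Ekedahl's class $\{BG\}$ in the Grothendieck ring of stacks \cite{Ekedahl} is equal to $1$. Totaro proves that (d) $\Rightarrow$ (c) $\Rightarrow$ (a), and that (a) makes the birational motive trivial.

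For a smooth proper variety he also proves the analog of (a) $\Rightarrow$ (d) \cite[Th.~4.1]{Totaro3}, by decomposing the diagonal in the manner of \cite{BS}. Properness cannot just be dropped. He points out that the complement of a curve of genus one in the affine plane has the Chow K\"unneth property without being mixed Tate. The main theorem says that nothing of this kind happens for $BG$.

In the other direction, we prove in \S\ref{sec:example}:

\begin{theorem*}
Let $k = \bC$. There is a finite group $G$ such that $BG$ is stably rational and $\{BG\} = 1$, but for which (a)--(e) all fail.
\end{theorem*}

A stably rational $BG$ has trivial birational motive. So three of the six properties are equivalent, and the remaining three, even taken together, do not imply them.

\subsection{Representations on $K$-theory}
\label{intro:smooth}
The idea behind the main theorem comes from Treumann's paper \cite{Treumann}, on actions of $G$ on modules over $p$-adic $K$-theory. He explains in \cite[\S1.7]{Treumann} that such modules form a \emph{smooth} deformation of modular representation theory. Over $\bZ_p$ the trivial representation is not compact when $p$ divides $|G|$, and neither is the diagonal bimodule. Over $p$-complete $K$-theory both are compact, because the Tate construction vanishes \cite{GS}. The related self-duality of $K(n)^*(BG)$ is due to Strickland \cite{Strickland}, and is greatly generalized in \cite{HL}.

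A well-behaved diagonal is exactly what is missing if one tries to run the argument of \cite[Th.~4.1]{Totaro3} for $BG$. So we let $G$ act on a \emph{motivic} Morava $K$-theory $E$. We prove in \S\ref{subsec:vanishing} that the Tate construction vanishes here too. We do not know a reference for this, and it is the main step. It follows that the identity map of the cochain spectrum $E^{BG}$ factors through one algebraic cobordism class on $B \times B$, where $B$ is a finite-dimensional approximation to $BG$. Condition (b) decomposes that class. Finally we let the height of $E$ grow until it is large compared to the dimension of the varieties in play, and read off a statement about ordinary motives.

Ordinary $K$-theory would not be enough for this: we need arbitrarily large heights.

\subsection{The cycle map to cobordism}
\label{intro:cobordism}
Let $k = \bC$. Totaro \cite{Totaro1} has factored the cycle map of $BG$ through a homomorphism
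\begin{equation}
\label{eq:cycle}
\CH^*BG \to \MU^*BG \,\hat{\otimes}_{\MU^*}\, \bZ.
\end{equation}
The target is the quotient of $\MU^*BG$ by the closure of the ideal generated by $\MU^{<0}$. He conjectured that \eqref{eq:cycle} is an isomorphism whenever $\MU^*BG$ is concentrated in even degrees. This has been checked for a number of families of groups by computing both sides; see \cite{Totaro1,Totaro2}, and \cite{Kameko} for a discussion of the conjecture. In \S\ref{sec:cobordism} we prove the following, without computing either side:

\begin{theorem*}
Suppose $G$ satisfies the conditions of the main theorem over $\bC$. Then $\MU^*BG$ is concentrated in even degrees, as is $K(n)^*BG$ for every prime and every $n \geq 1$, and \eqref{eq:cycle} is an isomorphism.
\end{theorem*}

\subsection{Examples}
\label{intro:examples}
We keep $k = \bC$. Totaro has verified (a) for all $p$-groups of order at most $p^4$, and for all groups of order $32$ \cite[\S3]{Totaro3}. By a transfer argument, (a) holds for $G$ if it holds for the Sylow subgroups of $G$. Hence:

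\begin{corollary*}
Suppose that each Sylow $p$-subgroup of $G$ has order at most $p^4$, or order $32$. Then $BG$ is mixed Tate, and \eqref{eq:cycle} is an isomorphism.
\end{corollary*}

That groups of order $p^3$ are mixed Tate is a theorem of P\u{a}durariu \cite{Padurariu}. The evenness of Morava $K$-theory for groups of order $32$, which we obtain along the way, is a theorem of Schuster \cite{Schuster}.

The bound is sharp. There are groups of order $p^5$ for each odd $p$, and of order $64$, whose unramified Brauer group is nonzero \cite{HKK}. For these (a) fails, even with $\bF_p$-coefficients \cite[Cor.~3.1]{Totaro3}. The resulting counterexamples to the K\"unneth formula in \cite{Totaro3} pair $BG$ with an auxiliary variety. We now see that a second copy of $BG$ will do:

\begin{corollary*}
For these groups, $\CH^*BG \otimes \CH^*BG \to \CH^*B(G \times G)$ is not surjective over $\bC$.
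\end{corollary*}

The same conclusion holds for the Sylow $p$-subgroup of $\GL_4(\bF_p)$, for $p$ odd, since that group has odd Morava $K$-theory \cite{Kriz,KL}.

\subsection{Questions}

\subsubsection{Even groups}
We do not prove the conjecture of \S\ref{intro:cobordism} for every group with even cobordism. If $K(n)^*BG$ is even for all $p$ and $n$, must $BG$ be mixed Tate?

\subsubsection{The rest of the list}
Our methods do not decide the implications among the last three properties of \S\ref{intro:question}, or whether (d) implies stable rationality or $\{BG\} = 1$.

\subsubsection{Algebraic groups}
Is the main theorem true for affine groups of positive dimension? For these the Euler classes of \S\ref{subsec:euler} need not be nilpotent.

\subsection{Notation}
\label{intro:notation}
Write $\SH$ for the stable $\infty$-category of motivic spectra over $k$, and $\bS$ for its unit. Put $E\{j\} = \Sigma^{2j,j}E$. Write $F(-,-)$ for internal function spectra, $Y_+$ for the suspension spectrum of $Y$, and $E^Y = F(Y_+,E)$. The suspension spectra of smooth varieties are compact and, in characteristic zero, dualizable \cite{RO}. A spectrum is \emph{cellular} if it lies in the localizing subcategory generated by the $\bS\{j\}$.

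Fix a faithful representation $V$ of $G$. Let $U_m \subset V^m$ be the open set where $G$ acts freely, and put $B_m = U_m/G$. We embed $U_m$ in $U_{m+1}$ by $u \mapsto (u,0)$, and set
\[
U_\infty = \varinjlim U_m, \qquad BG = \varinjlim B_m.
\]
The map $\CH^iBG \to \CH^iB_m$ is surjective, and is bijective for $i < m$. The same holds for $BG \times BG$ and $B_m \times B_m$.

\section{Modules of height $n$}

In this section and the next, we fix a prime $p$.

\subsection{Algebraic cobordism}
\label{subsec:MGL}
Let $\bM$ be the $p$-localization of the algebraic cobordism spectrum, a commutative ring spectrum in $\SH$. For a smooth variety $Y$ put $\Omega^i(Y) = \bM^{2i,i}(Y)$. We use the following facts from \cite{Hoyois1,Levine,LM}.
\begin{enumerate}
\item The ring $L = \Omega^*(\mathrm{Spec}\, k)$ is the $p$-local Lazard ring $\bZ_{(p)}[a_1,a_2,\ldots]$, with $a_j$ in degree $-j$. We choose the generators so that $v_n := a_{p^n-1}$ is the coefficient of $x^{p^n}$ in the $p$-series $[p](x)$ of the formal group law.
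\item The spectrum $\bM$ is cellular and effective, and $\bM/(a_1,a_2,\ldots)$ is the motivic cohomology spectrum $H\bZ_{(p)}$. The spectrum $H\bZ$ is cellular.
\item We have $\bM^{a,b}(Y) = 0$ for $a > 2b$, and $\Omega^i(Y) = 0$ for $i > \dim Y$.
\item We have $\Omega^*(Y)/(a_1,a_2,\ldots) = \CH^*(Y)_{(p)}$, and restriction to an open subset is surjective on $\Omega^*$.
\end{enumerate}
By (3) and descending induction on degree, a set of homogeneous classes generates $\Omega^*(Y)$ over $L$ as soon as it spans $\CH^*(Y)_{(p)}$.

The inclusion $B_m \to B_{m+1}$ is the zero section of the vector bundle $(U_m \times V)/G$, followed by an open embedding. So $\Omega^*(B_{m+1}) \to \Omega^*(B_m)$ is surjective.

\subsection{Morava $K$-theories and their thickenings}
\label{subsec:thick}
Say that an $\bM$-module $E$ has \emph{height $n$} if $p, v_1, \ldots, v_{n-1}$ act nilpotently on $E$, and $v_n$ acts invertibly. Here are the examples we need. Let $n,s \geq 1$, and put $w = p^n - 1$. Let $\bk_{s,n}$ be the quotient of $\bM$ by the elements
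\[
p^s, \qquad a_j^s \quad (j \leq s,\ j \neq w), \qquad a_j \quad (j > s,\ j \neq w),
\]
and put $\bK_{s,n} = \bk_{s,n}[v_n^{-1}]$. This has height $n$, since $x^2$ acts by zero on $\bM/x$ for any $x$. When $s = 1$ it is motivic Morava $K$-theory. No multiplication on these modules will be used.

The quotient $\bk_{s,n}/v_n$ is a finite extension of spectra $H\bF_p\{j\}$ with $0 \leq j \leq s^3$. Therefore:
\begin{equation}
\label{eq:cofiber}
\parbox{0.8\textwidth}{the cofiber of $\bk_{s,n} \to \bK_{s,n}$ is a filtered colimit of finite extensions of spectra $H\bF_p\{j\}$ with $j \leq s^3 - w$. For $s = 1$, only $j \leq -w$ occur.}
\end{equation}

When $k = \bC$, write $\Real$ for Betti realization. It is symmetric monoidal, preserves colimits, and carries $\bM$ to $\MU_{(p)}$.

\begin{lemma*}
Let $Y$ be a smooth variety and let $E = \bK_{s,n}$.
\begin{enumerate}
\item $E^{2*,*}(Y)$ is obtained from $\Omega^*(Y)$ by killing the elements listed above and inverting $v_n$. In particular $\pi_{2i,i}E$ is finite. If $k = \bC$ it maps isomorphically to $\pi_{2i}\Real E$, and $\Real E$ has no odd homotopy.
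\item Suppose $s > \dim Y - i$ and $w > i + s^3 + 1$. Then $\Omega^i(Y)/p^s \to E^{2i,i}(Y)$ is bijective. If $k = \bC$, then $(\MU/p^s)^a(Y(\bC)) \to (\Real E)^a(Y(\bC))$ is also bijective for $a = 2i$ and $a = 2i+1$.
\end{enumerate}
\end{lemma*}

\begin{proof}
Suppose an $\bM$-module $A$ has $A^{a,b}(Y) = 0$ for $a > 2b$, and let $x \in L$ be homogeneous. The long exact sequence shows that $A/x$ has the same property, and that $(A/x)^{2*,*}(Y) = A^{2*,*}(Y)/x$. Since $Y_+$ is compact, the first claim of (1) follows. The listed elements form a regular sequence in $L = \pi_*\MU_{(p)}$, which gives the rest of (1).

Apart from $p^s$, the listed elements have degree at most $-s$. So the submodule they generate vanishes in $\Omega^i(Y)$, and $\bk_{s,n}^{2i,i}(Y) = \Omega^i(Y)/p^s$. Likewise the fiber of $\MU/p^s \to \Real\,\bk_{s,n}$ has no homotopy below degree $2s$, so its cohomology on $Y(\bC)$ vanishes in degrees $\geq 2i$. By \eqref{eq:cofiber}, inverting $v_n$ does not change the groups in question, since motivic cohomology vanishes in negative weights and singular cohomology vanishes in negative degrees.
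\end{proof}

\section{Representations on modules of height $n$}

\subsection{Equivariant motivic spectra}
\label{subsec:equivariant}
Let $\SH^G$ be the category of genuine motivic $G$-spectra over $k$ \cite{Hoyois2,GH}. Every smooth quasi-projective $G$-scheme $Y$ has a compact suspension spectrum $Y_+$. Homotopy invariance for equivariant vector bundles holds, as does the purity isomorphism. For a representation $W$, the sphere $T^W = W/(W - 0)$ is invertible. Restriction to a subgroup has a left adjoint, induction, which satisfies the projection formula.

We regard $E \in \SH$ as a $G$-spectrum with trivial action. This functor has a right adjoint $A \mapsto A^G$, which preserves colimits. The map $E \wedge A^G \to (E \wedge A)^G$ is an equivalence: this is formal for dualizable $E$, and those generate $\SH$.

Suppose $G$ acts freely on $Y$. Then $G$-spectra over $Y$ are the same as spectra over $Y/G$, and $Y \times U_\infty \to Y$ is an equivalence. Moreover there are equivalences
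\begin{equation}
\label{eq:adams}
F(Y_+,E)^G \simeq E^{Y/G}, \qquad (E \wedge Y_+)^G \simeq E \wedge (Y/G)_+.
\end{equation}
The second is the deep one. For $E = \bS$ it is the motivic Adams isomorphism of Gepner and Heller \cite[\S6]{GH}, and the general case follows by the previous paragraph.

For $1 \leq m \leq \infty$ let $\tU_m$ be the cofiber of $U_{m+} \to \bS$, and put $\tU_0 = \bS$. Then $\tU_\infty$ is an idempotent algebra, and $Y_+ \wedge \tU_\infty = 0$ for free $Y$. The \emph{trivial representation on $E$}, in the sense of Borel, is
\[
\ul{E} = F(U_{\infty+}, E).
\]
We have $\ul{E}^G = E^{BG}$. The map $E \to \ul{E}$ becomes an equivalence after applying $U_{m+} \wedge -$ or $F(U_{m+},-)$, since its fiber is a $\tU_\infty$-module. The construction $E \mapsto \ul{E}$ takes rings to rings and modules to modules.

For the rest of this section, $E$ is an $\bM$-module of height $n$, and $\bR$ is the associative $\bM$-algebra of $\bM$-linear endomorphisms of $E$. The elements $p,v_1,\ldots,v_{n-1}$ are nilpotent in $\pi_{*,*}\bR$, and $v_n$ is invertible there.

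\subsection{Euler classes}
\label{subsec:euler}
The topological analog of the following lemma lies behind Ravenel's finiteness theorem \cite{Ravenel}.

\begin{lemma*}
Let $N \subset G$ be a subgroup and $W$ a nonzero representation of $N$. Then $T^{\infty W} \wedge \ul{\bR} = 0$ in $\SH^N$, where $T^{\infty W} = \varinjlim T^{jW}$.
\end{lemma*}

\begin{proof}
Put $d = \dim W$ and $BN = \varinjlim U_m/N$. The Thom class of the vector bundle $W$ on $BN$ gives a map $T^W \wedge \ul{\bR} \to \ul{\bR}\{d\}$. Both sides have the form $F(U_{\infty+},-)$, and over each $U_m$ the map is the Thom isomorphism on $U_m/N$. So it is an equivalence. It identifies $\ul{\bR} \to T^W \wedge \ul{\bR}$ with multiplication by the top Chern class $c_d(W)$. It is thus enough to show that $c_d(W)$ is nilpotent in $\bR^{*,*}(BN)$. Note that classes coming from $\bM^{2*,*}(BN)$ are central in this ring.

Let $r = |N|$, and write $\prod_{i=1}^d [r](x_i)$ as a power series $P(c_1,\ldots,c_d)$ in the elementary symmetric functions of the $x_i$. It is an element of $\bM^{2*,*}(B\GL_d)$, so we may evaluate it on $W$. By the splitting principle, the restriction of $P(W)$ to $U_m/N$ is $c_d(\psi^r W)$, where $\psi^r$ is the Adams operation. Comparing characters shows that $\psi^rW$ is the trivial representation of dimension $d$. So $P(W)$ vanishes on every $U_m/N$. A class on a sequential colimit that vanishes at every finite stage has square zero, so $P(W)$ is nilpotent.

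Modulo $(p,v_1,\ldots,v_{n-1})$, the series $[p](x)$ begins with $v_nx^{p^n}$. Hence $[r](x)$ begins with $\lambda v_n^a x^b$, for some $a \geq 0$, $b \geq 1$ and $\lambda \in \bZ_{(p)}^\times$. We can therefore write
\[
P = c_d^{\,b}\, Q + pf_0 + v_1f_1 + \cdots + v_{n-1}f_{n-1},
\]
where $Q$ and the $f_i$ are power series in $c_1,\ldots,c_d$, and $Q$ has constant term $\lambda^dv_n^{ad}$. It follows that $c_d(W)^bQ(W)$ is nilpotent in $\bR^{*,*}(BN)$. Chern classes are nilpotent on each $U_m/N$, so $Q(W)$ acts invertibly on each $\bR^{U_m/N}$, and hence on their limit $\bR^{BN}$. Thus $c_d(W)$ is nilpotent.
\end{proof}

\subsection{Vanishing of the Tate construction}
\label{subsec:vanishing}

\begin{theorem*}
$\tU_\infty \wedge \ul{\bR} = 0$ in $\SH^G$.
\end{theorem*}

\begin{proof}
Put $Z = \tU_\infty \wedge \ul{\bR}$. We will show that $Y_+ \wedge Z = 0$ for every smooth quasi-projective $G$-scheme $Y$; the theorem is the case of a point. Use induction on the largest order $h$ of the stabilizer of a geometric point of $Y$. If $h = 1$, or $Y$ is empty, then $Y_+ \wedge \tU_\infty$ is already zero.

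Let $h > 1$. The fixed loci $Y^H$, for the subgroups $H$ of order $h$, are smooth and closed, and they are disjoint by the maximality of $h$. Let $Y'$ be their union and $\nu$ its normal bundle. The inductive hypothesis applies to $Y - Y'$. It also applies to $\nu - Y'$, because $H$ fixes no nonzero normal vector to $Y^H$. By purity,
\[
Y/(Y - Y') \simeq \nu/(\nu - Y'),
\]
and $\nu \simeq Y'$. So it suffices to show that $Y'_+ \wedge Z = 0$.

Now $Y'$ is a disjoint union of $G$-schemes $G \times_N Y^H$, where $N$ is the normalizer of $H$. Let $W$ be the kernel of $k[N] \to k[N/H]$. It is a nonzero representation of $N$ with $W^H = 0$. The cofiber of $\varinjlim_j (W^j - 0)_+ \to \bS$ is $T^{\infty W}$. So the Lemma of \S\ref{subsec:euler} and the projection formula give
\[
(G \times_N Y^H)_+ \wedge Z \;\simeq\; \varinjlim_j \big(G \times_N (Y^H \times (W^j - 0))\big)_+ \wedge Z.
\]
Every stabilizer on the right is conjugate to a proper subgroup of $H$, so the right side vanishes by induction.
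\end{proof}

\subsection{The diagonal}
\label{subsec:diagonal}
Using \eqref{eq:adams} twice, we obtain a map
\begin{equation}
\label{eq:delta}
E \wedge B_{m+} \simeq (E \wedge U_{m+})^G \to E^G \to F(U_{m+},E)^G \simeq E^{B_m}.
\end{equation}
It is defined for any spectrum in place of $E$. Each of its terms is obtained by smashing $E$ with the corresponding term for $\bS$, and the same goes for the arrows; for the last term, we use that $B_{m+}$ is dualizable. So \eqref{eq:delta} is $E \wedge_{\bM} \delta_m$, where $\delta_m$ is an $\bM$-linear map $\bM \wedge B_{m+} \to \bM^{B_m}$ that does not depend on $E$. Such a map is the same as a class
\[
\delta_m \in \Omega^0(B_m \times B_m).
\]
This class plays the role of the diagonal. We will not need a formula for it.

\begin{prop*}
\hfill
\begin{enumerate}
\item The fibers of the maps $E^{BG} \to E^{B_m}$ form a pro-zero tower.
\item For $m$ large, the identity map of $E^{BG}$ factors through $E \wedge_{\bM} \delta_m$.
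\end{enumerate}
\end{prop*}

\begin{proof}
Let $l \geq 0$. Since $\tU_l$ is compact, the Theorem of \S\ref{subsec:vanishing} shows that $\tU_l \to \tU_m \wedge \ul{\bR}$ is null for $m$ large. Equivalently, $\tU_l \wedge \ul{\bR} \to \tU_m \wedge \ul{\bR}$ is null as a map of $\ul{\bR}$-modules. Mapping into the module $\ul{E}$, we see that $F(\tU_m,\ul{E}) \to F(\tU_l,\ul{E})$ is null. The fiber of $E^{BG} \to E^{B_m}$ is $F(\tU_m,\ul{E})^G$, so this proves (1).

Now take $l = 0$. As $F(\tU_m,\ul{E}) \to \ul{E}$ is null, the map $\ul{E} \to F(U_{m+},\ul{E})$ has a retraction. The map $\ul{E} \to \tU_m \wedge \ul{E}$ is also null, since it factors as
\[
\ul{E} \to \tU_m \wedge \ul{\bR} \wedge \ul{E} \to \tU_m \wedge \ul{E}.
\]
So $U_{m+} \wedge \ul{E} \to \ul{E}$ has a section. Hence the identity of $\ul{E}$ factors through the composite
\[
U_{m+} \wedge \ul{E} \to \ul{E} \to F(U_{m+},\ul{E}).
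\]
In the two outer terms we may replace $\ul{E}$ by $E$. Then, on fixed points, this composite is \eqref{eq:delta}. This proves (2).
\end{proof}

\subsection{Decomposing the diagonal}
\label{subsec:decompose}

\begin{corollary*}
If $G$ satisfies (b), then $E^{BG}$ is a retract of a finite direct sum of spectra $E\{j\}$.
\end{corollary*}

\begin{proof}
By (b) and \S\ref{intro:notation}, the group $\CH^*(B_m \times B_m)$ is spanned by external products. By \S\ref{subsec:MGL}, the same is then true of $\Omega^*(B_m \times B_m)$. Thus $\delta_m$ is a finite sum $\sum \alpha_t \times \beta_t$, with $\alpha_t \in \Omega^{j_t}(B_m)$ and $\beta_t \in \Omega^{-j_t}(B_m)$. This says that $\delta_m$ factors as
\[
\bM \wedge B_{m+} \xrightarrow{(\alpha_t)} \bigoplus_t \bM\{j_t\} \xrightarrow{(\beta_t)} \bM^{B_m}.
\]
Tensor with $E$ and apply part (2) of the Proposition of \S\ref{subsec:diagonal}.
\end{proof}

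\section{The motive of $BG$}
\label{sec:tate}

We now prove the main theorem. The implications (d) $\Rightarrow$ (c) $\Rightarrow$ (a) are in \cite{Totaro3}. We show that (a) $\Rightarrow$ (b) $\Rightarrow$ (d), and then treat (e).

\subsection{From (a) to (b)}
This step is standard. If (a) holds, then $\CH_*B_m \to \CH_*(B_m)_F$ is surjective for every finitely generated $F$. Let $Y$ be a variety. Taking $F = k(Y)$, we find that every cycle on $B_m \times Y$ is rationally equivalent to an external product plus a cycle supported over a proper closed subset of $Y$. By induction on $\dim Y$, the group $\CH_*(B_m \times Y)$ is spanned by external products. Taking $Y = B_m$ and letting $m$ grow gives (b).

\subsection{Large heights}
\label{subsec:large}
The next proposition recovers an ordinary motive from a Morava $K$-theory of large height. Write $M^c(X)$ for the motive of $X$ with compact supports. A motive is \emph{mixed Tate} if it lies in the localizing subcategory generated by the Tate motives $\bZ(j)$. We identify motives with $H\bZ$-modules \cite{RO}.

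\begin{prop*}
Let $X$ be a smooth variety of dimension $d$, let $p^n - 1 > d$, and put $\bK = \bK_{1,n}$. If $\bK^X$ lies in the thick subcategory of $\SH$ generated by the $\bK\{j\}$, then $M^c(X)/p$ is mixed Tate.
\end{prop*}

\begin{proof}
Put $\bk = \bk_{1,n}$ and $w = p^n - 1$. Let $D = F(X_+,\bS)\{d\}$, so that $M^c(X) = H\bZ \wedge D$. Recall that a spectrum is \emph{effective} if it lies in the localizing subcategory generated by the $Y_+$ for smooth $Y$. Let $f_0$ be the right adjoint to the inclusion of that subcategory. We claim that
\[
f_0(\bK \wedge D) = \bk \wedge D.
\]

Choose a smooth projective compactification of $X$ whose boundary has simple normal crossings. By the Gysin triangles, $\bM \wedge X_+$ is a finite extension of shifts of the modules $\bM \wedge P_+\{d - \dim P\}$, where $P$ runs through the closed strata. By Poincar\'e duality, $\bM \wedge D$ is then a finite extension of shifts of the $\bM \wedge P_+$. Hence $\bk \wedge D$ is effective. On the other hand, for $j \leq -w$, the maps from shifts of $Y_+$ to $H\bF_p\{j\} \wedge D$ are the motivic cohomology of $Y \times X$ in weight $d + j < 0$. These vanish. By \eqref{eq:cofiber}, $f_0$ kills the cofiber of $\bk \wedge D \to \bK \wedge D$, which proves the claim.

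In the same way, $f_0(\bK\{j\}) = \bk\{j\}$ for $0 \leq j < w$. Every $\bK\{j\}$ is equivalent to one of these, by periodicity. Since $f_0$ is exact, the hypothesis implies that $\bk \wedge D$ lies in the thick subcategory generated by the $\bk\{j\}$. In particular it is cellular. Taking the cofiber of $v_n$, we find that $A = H\bF_p \wedge D$ is cellular.

The $H\bZ$-module $A$ is $M^c(X)/p$. Its bar resolution presents it as a colimit of the free $H\bZ$-modules on the spectra $H\bZ^{\wedge i} \wedge A$, for $i \geq 0$. These spectra are cellular, so $A$ is mixed Tate.
\end{proof}

\subsection{From (b) to (d)}
Let $X = \GL(V)/G$. By \cite[\S8]{Totaro3}, $BG$ is mixed Tate if and only if $M^c(X)$ is. Fix $p$, choose $n$ with $p^n - 1 > \dim X$, and put $\bK = \bK_{1,n}$.

For $0 \leq i \leq \dim V$, let $X_i$ be the variety of $i$-tuples of linearly independent vectors in $V$, and let
\[
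X_i' = \varinjlim_m\, (X_i \times U_m)/G.
\]
Then $X_0' = BG$. For $i = \dim V$ the action on $X_i = \GL(V)$ is free, so that $X_i' \simeq X$. Each $X_{i+1}$ is the complement, in $X_i \times V$, of a subbundle of corank $c = \dim V - i$. This gives Gysin triangles
\[
\bK^{X_i'}\{-c\} \to \bK^{X_i'} \to \bK^{X_{i+1}'}.
\]
By \S\ref{subsec:decompose} and induction on $i$, the spectrum $\bK^X$ lies in the thick subcategory generated by the $\bK\{j\}$. By \S\ref{subsec:large}, $M^c(X)/p$ is mixed Tate.

This holds for every $p$, so $M^c(X) \otimes \bQ/\bZ$ is mixed Tate. So is $M^c(X) \otimes \bQ$, which is a summand of $M^c(\GL(V)) \otimes \bQ$. Therefore $M^c(X)$ is mixed Tate, which proves (d).

\subsection{Finite generation}
\label{subsec:finite}

\begin{lemma*}
If $G$ satisfies (b), then $\Omega^i(B_m)/p^s$ is finite for all $p$, $i$, $m$ and $s$.
\end{lemma*}

\begin{proof}
We may increase $s$. So by the Lemma of \S\ref{subsec:thick}, we may assume that the group in question is $E^{2i,i}(B_m)$, with $E = \bK_{s,n}$. By part (1) of that Lemma and \S\ref{subsec:MGL}, the tower $\{E^{2i,i}(B_l)\}_l$ has surjective transition maps. Its limit is $E^{2i,i}(BG)$ by \S\ref{subsec:diagonal}, and this group is finite by \S\ref{subsec:decompose}.
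\end{proof}

Suppose (b) holds. For $i > 0$ the group $\CH^iBG$ is killed by $|G|$, so the Lemma shows that it is finite. The quotient of $\CH^*BG$ by the Chern classes of $V$ is $\CH^*(\GL(V)/G)$ \cite{Totaro1}, which vanishes in large degrees. So $\CH^*BG$ is a finitely generated ring. Condition (d) is preserved by field extension, so this gives (e).

Conversely, suppose that $k$ is algebraically closed and (a) fails. By \cite[Lem.~2.5]{Totaro3} applied to a suitable $B_m$, there are $F$ and $i$ for which the group $\CH^iBG_F$ is not finitely generated. So (e) fails. This completes the proof of the main theorem. \qed

\section{Complex cobordism}
\label{sec:cobordism}

In this section $k = \bC$ and $G$ satisfies (b). We prove the Theorem of \S\ref{intro:cobordism}. The device of testing a cobordism class on a finite complex against a theory of large height is borrowed from \cite{RWY}. Note that $\varinjlim B_m(\bC)$ is a model for the topological classifying space of $G$.

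\subsection{Comparison at height $n$}
\label{subsec:heightn}

\begin{lemma*}
Let $E = \bK_{s,n}$. The realization map
\[
\varprojlim_m E^{2i,i}(B_m) \to \varprojlim_m\, (\Real E)^{2i}(B_m(\bC))
\]
is bijective, and $\varprojlim_m (\Real E)^{2i+1}(B_m(\bC)) = 0$. These limits of topological groups are the $\Real E$-cohomology of $BG$.
\end{lemma*}

\begin{proof}
Since $B_{m+}$ is dualizable, $\Real(E^{B_m}) = (\Real E)^{B_m(\bC)}$. An exact functor preserves pro-zero towers. So by part (1) of the Proposition of \S\ref{subsec:diagonal}, all of the towers in the statement are pro-constant. Their limits are $\pi_{-2i,-i}A$, $\pi_{-2i}\Real A$ and $\pi_{-2i-1}\Real A$, where $A = E^{BG}$.

By part (1) of the Lemma of \S\ref{subsec:thick}, if we put $E\{j\}$ in place of $A$, then the first of these groups maps isomorphically to the second, and the third vanishes. These properties pass to finite sums and retracts. So they hold for $A$, by \S\ref{subsec:decompose}.
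\end{proof}

Taking $s = 1$ shows that $K(n)^*BG$ is concentrated in even degrees.

\subsection{Proof of the Theorem of \S\ref{intro:cobordism}}
Fix $p$, and put
\[
\mathcal{A}^i = \varprojlim_{m,s} \Omega^i(B_m)/p^s, \qquad \mathcal{T}^a = \varprojlim_{m,s}\, (\MU/p^s)^a(B_m(\bC)).
\]
Both are limits of finite groups, the first by \S\ref{subsec:finite}. In particular there are no $\varprojlim^1$ terms, and $\mathcal{T}^*$ is the $p$-complete cobordism of $BG$. We claim that $\mathcal{A}^i \to \mathcal{T}^{2i}$ is bijective and that $\mathcal{T}^{2i+1} = 0$.

Fix $i$. The pairs $(m,s)$ with $s > \dim B_m - i$ are cofinal. For such a pair, choose $n$ so large that part (2) of the Lemma of \S\ref{subsec:thick} applies to $Y = B_m$, and put $E = \bK_{s,n}$. Then the $(m,s)$-component of an element of $\mathcal{A}^i$, $\mathcal{T}^{2i}$ or $\mathcal{T}^{2i+1}$ can be read off from its image in the corresponding limit of \S\ref{subsec:heightn}. By that Lemma:
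\begin{enumerate}
\item every element of $\mathcal{T}^{2i+1}$ has $(m,s)$-component zero;
\item every element of the kernel of $\mathcal{A}^i \to \mathcal{T}^{2i}$ has $(m,s)$-component zero;
\item the $(m,s)$-component of any $y \in \mathcal{T}^{2i}$ lies in the image of $\Omega^i(B_m)/p^s$.
\end{enumerate}
In (3), the sets of preimages form an inverse system of nonempty finite sets, so $y$ comes from $\mathcal{A}^i$. This proves the claim.

The bijection $\mathcal{A}^* \to \mathcal{T}^{2*}$ is $L$-linear. In each degree it is a continuous map of profinite groups, hence a homeomorphism. Now divide both sides by the closure of the ideal generated by $a_1,a_2,\ldots$. Since $\mathcal{A}^*$ surjects onto every $\Omega^*(B_m)/p^s$, the left side becomes, in degree $i$,
\[
\varprojlim_{m,s} \CH^i(B_m)/p^s = \CH^iBG \otimes \bZ_p.
\]
The resulting isomorphism is the $p$-completion of \eqref{eq:cycle}, because Totaro's cycle map is induced by realization of algebraic cobordism \cite{LM}.

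Finally, each side of \eqref{eq:cycle} is the direct sum of $\bZ$, in degree zero, and a reduced part. The groups $\CH^iBG$ for $i > 0$ are finite, and the reduced cobordism groups of $BG$ are profinite and are the products of their $p$-completions. So \eqref{eq:cycle} is an isomorphism, and $\MU^*BG$ vanishes in odd degrees. \qed

\section{A stably rational group}
\label{sec:example}

This section is elementary, and $k = \bC$ throughout. We prove the Theorem of \S\ref{intro:question}.

Let $H$ be a $p$-group for which $\CH^*(BH)/p \to \CH^*(BH_F)/p$ fails to be surjective for some finitely generated $F$, as in \S\ref{intro:examples}. Embed $H$ in a symmetric group $S$. Let $I = S/H$, with base point $i_0$, and put
\[
G = \mu_p^I \rtimes S.
\]

\subsection{Stable rationality}
Let $W$ be the standard permutation representation of $S$. Then $\bA^I \times W$ is a faithful representation of $G$. Raising the coordinates of $\bA^I$ to the $p$th power identifies its quotient by $\mu_p^I$ with $\bA^I \times W$ again, now as a faithful linear representation of $S$. So $BG$ is stably birational to $BS$, which is stably rational.

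\subsection{Ekedahl's class}
We work in the Grothendieck ring of stacks. There a vector bundle of rank $r$ has class $\bL^r$ times that of its base, and $\bL^r - 1$ is invertible for $r > 0$. Ekedahl \cite{Ekedahl} has shown that $\{BS\} = 1$ for a symmetric group. So $\{BG\} = 1$ is a special case of the following.

\begin{lemma*}
Let $S$ be any finite group, $I$ a finite $S$-set, and $Z$ an $S$-variety. Let $\mu_p^I$ act trivially on $Z$. Then $\{[Z/(\mu_p^I \rtimes S)]\} = \{[Z/S]\}$.
\end{lemma*}

\begin{proof}
Use induction on $r = |I|$, the case $r = 0$ being trivial. Stratify $\bA^I$ by the set $J \subset I$ of nonzero coordinates, and let $S_J$ be the stabilizer of $J$. The corresponding stratum of $[(Z \times \bA^I)/(\mu_p^I \rtimes S)]$ is
\[
[(Z \times \bG_m^J)/(\mu_p^I \rtimes S_J)] \cong [(Z \times \bG_m^J)/(\mu_p^{I - J} \rtimes S_J)],
\]
where the isomorphism is the $p$th power map. For nonempty $J$, the inductive hypothesis shows that this has the same class as $[(Z \times \bG_m^J)/S_J]$. Sum over the $S$-orbits of subsets $J$. If $x$ and $y$ denote the two classes in the statement, we get $\bL^rx = x + (\bL^r - 1)y$. Hence $x = y$.
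\end{proof}

\subsection{Chow groups}
The stabilizer in $G$ of $i_0$ is $G_0 = \mu_p^I \rtimes H$. It has a projection $q:G_0 \to H$, and a character $\chi$ given by the $i_0$-coordinate. Let $C \cong \mu_p$ be the $i_0$-factor of $\mu_p^I$. Then $C \times H$ is a subgroup of $G$, and
\[
\CH^*(B(C \times H)_F)/p = (\CH^*(BH_F)/p)[t], \qquad t = c_1(\chi).
\]
For $\alpha \in \CH^*(BH_F)/p$, let $\Phi(\alpha) \in \CH^*(BG_F)/p$ be the transfer of $c_1(\chi)\, q^*\alpha$ from $G_0$ to $G$.

Restrict $\Phi(\alpha)$ to $C \times H$. The double coset formula has one term for each orbit of $H$ on $I$. The term for the orbit of $i \neq i_0$ vanishes, because the $i$-coordinate is a trivial character of the stabilizer of $i$ in $C \times H$. The remaining term is $t\alpha$. So restricting to $C \times H$ and taking the coefficient of $t$ is a left inverse to $\Phi$.

Both maps commute with extension of the field. If $\CH^*BG \to \CH^*BG_F$ were surjective, then $\CH^*(BH)/p \to \CH^*(BH_F)/p$ would be surjective too, contrary to our choice of $H$. Thus (a) fails for $G$, and by the main theorem so do (b)--(e). \qed

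\end{document}
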